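\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\sd}{\mathrm{sd}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\one}{\mathbf 1}

\title{Robustly Learning Gaussian Mixtures at the Clustering Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

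\begin{document}
\maketitle

\begin{abstract}
We study mixtures of Gaussians on $\R^d$ with arbitrary covariances and weights at least $w$, when an $\eps$-fraction of the samples is adversarially corrupted. We give an algorithm that learns every component to total variation error $O((\eps/w)\log(w/\eps))$. It assumes only that $\eps$ is at most a small constant times $w$, and that the Bayes classifier recovers each cluster up to a small constant fraction of its size. Up to these constants, both assumptions are necessary for clustering. The algorithm uses $n=d^{O(w^{-2}\log^2(1/w))}/\poly(\eps)$ samples and time $2^{\poly(1/w)}\poly(n)$.

We also show that this exponent is essentially optimal for Statistical Query algorithms. They need complexity $d^{k^{2-o(1)}}$, even for $k$ components with nearly equal weights and arbitrarily small overlap, and even when $\eps=k^{-100}$.

The algorithm rests on a dimension-free descent step. From any bounded function that distinguishes a hypothesis Gaussian from the true one, it produces a better hypothesis with probability independent of $d$.
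\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

A Gaussian mixture is a distribution $M=\sum_{i=1}^k w_iG_i$ on $\R^d$ with unknown weights $w_i$ and unknown components $G_i=\cN(\mu_i,\Sigma_i)$. Efficient algorithms that recover the components go back to \cite{Das99} for separated mixtures and to \cite{MV10,BS10} in general. The problem is much harder when an adversary may replace an $\eps$-fraction of the samples. Even the case $k=1$ was solved only in \cite{DKKLMS16,LRV16}.

Diakonikolas, Hopkins, Kane and Karmalkar \cite{DHKK20}, and independently Bakshi and Kothari \cite{BK20}, gave robust algorithms for mixtures whose components have small \emph{overlap} $1-\TV(G_i,G_j)$. The main theorem of \cite{DHKK20} concerns weights at least $w$. It learns the components to error $\tilde O(\eps)$ in time $(d/\eps)^{F(w)}$, provided that $\eps$ and all overlaps are at most $f(w)$. The bound given for $F$ is a tower of exponentials. Ivkov and Kothari \cite{IK22} later reduced the exponent to an unspecified $\poly(1/w)$ and allowed $\eps\ll w/k$. Their clustering is built on estimates that are only guaranteed to have overlap $\exp(-\poly(1/w))$ with the true components.

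Clustering is information-theoretically possible under a much weaker separation. Write $\pi_i=w_iG_i/M$ for the posterior probability of component $i$.

\begin{definition}\label{def:clusterable}
A mixture is \emph{$\gamma$-clusterable} if $\E_{x\sim G_i}[1-\pi_i(x)]\le\gamma$ for every $i$.
\end{definition}

The least possible error mass of a test for membership in cluster $i$ is $\int\min(w_iG_i,M-w_iG_i)$. This lies between $w_i\E_{G_i}[1-\pi_i]$ and twice that quantity. So, up to a factor of $2$, the definition says that someone who knows $M$ can recover each cluster up to a $\gamma$-fraction of its size. It holds whenever all pairwise overlaps are at most $\gamma w/2$.

\begin{question}
Can every $\gamma$-clusterable mixture be learned with $\eps=\gamma w$, for an absolute constant $\gamma$? If so, what is the right exponent of $d$?
\end{question}

\subsection{Our Results and Techniques}

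The answer to the first question is yes.

\begin{theorem}[Main Result]\label{thm:main}
There are an absolute constant $\gamma>0$ and an algorithm with the following guarantee. Let $w\le1/2$ and $0<\eps\le\gamma w$. Let $M=\sum_{i\le k}w_iG_i$ be a $\gamma$-clusterable mixture on $\R^d$ with all $w_i\ge w$. Given $w$, $\eps$ and
\[
n=d^{O(w^{-2}\log^2(1/w))}/\poly(\eps)
\]
$\eps$-corrupted samples from $M$, the algorithm runs in time $2^{\poly(1/w)}\poly(n)$. With probability $0.99$ it returns $k$ Gaussians $H_i$ and weights $u_i$ such that, after relabeling,
\[
\max_i\TV(G_i,H_i)=O\Big(\frac\eps w\log\frac w\eps\Big),\qquad\sum_i|w_i-u_i|=O(\eps).
\]
\end{theorem}

All hidden constants are absolute. The condition $\eps=O(w)$ is necessary, since the adversary could otherwise erase a cluster. Error $\Omega(\eps/w)$ is unavoidable, and already for $k=1$ the logarithm cannot be removed by polynomial-time Statistical Query (SQ) algorithms \cite{DKS17}.

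For equal weights the exponent is $\tilde O(k^2)$. One might expect the truth to be $O(k)$, which matches the lower bound of \cite{DKS17} and is achievable for extremely small $\eps$ \cite{BDJKKV22}. Our second result shows that an inverse-polynomial fraction of outliers forces a quadratic exponent. Recall that an SQ algorithm with tolerance $\tau$ submits functions $f:\R^d\to[-1,1]$ and receives their expectations to within $\tau$.

\begin{theorem}[SQ Lower Bound]\label{thm:sq}
Fix $\kappa,C>0$. Let $k$ be sufficiently large, let $\beta>0$, and let $d\ge d_0(k,\beta)$. Consider mixtures of $k$ Gaussians on $\R^d$ with weights in $[\frac1{2k},\frac2k]$ and pairwise overlaps at most $\beta$. Suppose that an SQ algorithm, given any distribution within total variation distance $k^{-C}$ of such a mixture, finds with probability $2/3$ a Gaussian within distance $0.4$ of some component. Then it makes at least $2^{d^{1/4}}$ queries or uses tolerance below $d^{-k^{2-\kappa}}$.
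\end{theorem}

Along the way we obtain a list-decoding algorithm that may be useful elsewhere.

\begin{theorem}[List Decoding]\label{thm:list}
Let $\alpha\le1/2$ and $n=d^{O(\alpha^{-2}\log^2(1/\alpha))}$. Suppose that a set of $n$ points includes $99\%$ of an i.i.d.\ sample of size at least $\alpha n$ from $\cN(\mu,\Sigma)$. In time $2^{\poly(1/\alpha)}\poly(n)$ one can compute a list of $2^{\poly(1/\alpha)}$ pairs that, with probability $0.99$, includes some $(\hat\mu,\hat\Sigma)$ with
\[
|\hat\Sigma^{-1/2}(\mu-\hat\mu)|+\|\hat\Sigma^{-1/2}\Sigma\hat\Sigma^{-1/2}-I\|_F=O(\log(1/\alpha))\quad\text{and}\quad\Sigma\succeq\Omega(\alpha^2)\,\hat\Sigma.
\]
\end{theorem}

We do not know whether the factor $2^{\poly(1/w)}$ in the running time can be reduced. It does not affect the exponent of $d$.

\paragraph{Our Techniques.}
The algorithm keeps a hypothesis $H_i$ for each component and decreases $\KL(G_i\|H_i)$. Suppose that a bounded function $f$ distinguishes $G_i$ from $H_i$. Then the gradient and Hessian of a smoothed version of $f$, averaged over a few suitable points, give a descent direction. The number of points does not depend on $d$. Points drawn from $H_i$ itself are therefore suitable with probability independent of $d$. We make $\poly(1/w)$ such guesses and repeat the whole run $2^{\poly(1/w)}$ times.

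\paragraph{Distinguishing Functions.}
We find $f$ by convex programming over polynomials of degree $t=\tilde O(w^{-2})$. If $H_i$ is far from $G_i$, a one-sided polynomial regression on the data finds $f$. Otherwise $\sqrt{G_i/H_i}$ is close to a polynomial of degree $t/2$. Once this holds for every $i$, a concave program distinguishes the hypothesis mixture $Q$ from $M$, unless they are close in Hellinger distance.

\paragraph{From the Density to the Components.}
On most of cluster $i$, the function $\log Q$ is close to the quadratic $\log(w_iG_i)$, and the same guessing step recovers this quadratic. To choose among the runs, we prove that a clusterable mixture is robustly determined by its density. The proof restricts log-likelihood ratios to random ellipses, where they become trigonometric polynomials. A robust version of Fisher scoring then reaches the final accuracy.

\paragraph{The Lower Bound.}
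A grid of spacing about $1/k$ can nearly match $k^{2-o(1)}$ Gaussian moments, but its outermost points have tiny weights. We avoid small weights by placing $k$ tilted pancakes around a large circle in two extra coordinates. Above each point of the circle they form such a grid, and its light points are the tails of heavy pancakes centered elsewhere.

\subsection{Related and Prior Work}

The algorithms of \cite{LM21,BDJKKV22} need no separation. Their error is $\eps^{c(k)}$, so they need $\eps$ to be much smaller than any inverse polynomial in $k$. In that regime the exponent of $d$ in \cite{BDJKKV22} is smaller than ours. Liu and Moitra \cite{LM22} obtain density estimation with error $\tilde O(\eps)$ for constant $k$. Smaller exponents are known for centered components and for a common covariance \cite{BS23,ABBKS24}, with much larger factors depending on $w$. The strongest earlier SQ bound that we know for equal weights is $d^{\Omega(\log k)}$, and it needs no outliers \cite{DKKLP25}.

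Theorem~\ref{thm:list} should be compared with \cite{IK22}, which has error $\poly(1/\alpha)$ and time $d^{\poly(1/\alpha)}$ in a harsher corruption model. The algorithm of \cite{DKLPP23} runs in polynomial time and has Frobenius error $\poly(1/\alpha)$, but gives no lower bound on $\Sigma$.

We borrow several ideas. The first two steps of the loop in Section~\ref{sec:list} are a randomized form of the multifilter of \cite{DKS18,DKLPP23}. Alternating coarse estimation with Paley--Zygmund pruning is from \cite{IK22}. One-sided regression is from reliable learning \cite{KKM12}. Polynomial multiples of Gaussians serve as a relaxation in \cite{LM22}, and Lemma~\ref{lem:lowdeg} is a classical counterpart of the photon-number cutoff in \cite{ACCLM26}. Our Hellinger tests follow the tradition of Le Cam and Birg\'e; see \cite{BB18}. Alternating between estimates of a mean and of its covariance appears in \cite{DKKLMS16,LM22}. The passage from moment matching to SQ hardness follows \cite{FGRVX17,DKS17,DKS19}.

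\subsection{Organization}

Section~\ref{sec:prelim} collects standard facts. Section~\ref{sec:constant} gives an algorithm with constant accuracy and states the results behind it. These are proved in Sections~\ref{sec:tools}--\ref{sec:ident}. Section~\ref{sec:main} proves Theorem~\ref{thm:main}, and Section~\ref{sec:sq} proves Theorem~\ref{thm:sq}. Two computations are deferred to the Appendix.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
We assume $d\ge2$. Gaussians are nondegenerate unless we say otherwise. We identify a measure with its density, and a finite multiset with its uniform distribution. A \emph{quadratic} is a polynomial of degree at most $2$. We write $\|f\|_P$ for the $L^2(P)$ norm and $\sd_P(f)$ for the standard deviation. For finite measures let $h(P,P')=\|\sqrt P-\sqrt{P'}\|_2$. Every set $E$ satisfies
\begin{equation}\label{eq:transfer}
P'(E)\le2P(E)+2h(P,P')^2.
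\end{equation}
Until Section~\ref{sec:sq}, $o(1)$ denotes a quantity bounded by a function of $\gamma$ alone that tends to $0$ with $\gamma$.

\begin{definition}
An \emph{$\eps$-corrupted sample} is obtained from $n$ i.i.d.\ points by letting an adversary inspect them and replace at most $\eps n$ of them.
\end{definition}

We count operations on real numbers, including eigendecompositions and Gaussian sampling, and do not track bit complexity. Expectations under explicit distributions are estimated by sampling, to negligible inverse-polynomial error. Our convex programs have bounded objectives, so the ellipsoid method solves them to inverse-polynomial additive error \cite[Theorem 2.4]{Bub15}.

Many subroutines succeed only with probability $2^{-\poly(1/w)}$. These bounds hold conditionally on the past, so $\poly(1/w)$ calls all succeed with probability $2^{-\poly(1/w)}$. To \emph{guess} means to choose at random. A run that exceeds its time bound or meets an undefined step is abandoned.

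\begin{fact}[\cite{OD14,CW01}]\label{fact:quad}
Let $G$ be a Gaussian and $q\ne0$ a quadratic.
\begin{enumerate}
\item[(a)] $\|q\|_{L^p(G)}\le p\|q\|_G$ for $p\ge2$. Hence $\E_G|q|=\Omega(\|q\|_G)$, and $\log\E_Ge^{q-\E_Gq}=O(\sd_G(q)^2)$ when $\sd_G(q)$ is below an absolute constant.
\item[(b)] $G(|q|\le\theta\|q\|_G)=O(\sqrt\theta)$ for every $\theta>0$.
\end{enumerate}
\end{fact}

The \emph{coordinates of $H$} are affine coordinates in which $H=\cN(0,I)$. If $G=\cN(\mu,\Sigma)$ in these coordinates, put
\[
\Delta_H(G)^2=|\mu|^2+\|\Sigma-I\|_F^2,\qquad\lambda_H(G)=\min(1,\lambda_{\min}(\Sigma)).
\]
We call $G$ \emph{$B$-bounded} relative to $H$ if $\Delta_H(G)\le B$ and $\lambda_H(G)\ge1/B$. We write $U_s$ for the random map $x\mapsto\sqrt{1-s}\,x+\sqrt s\,g$ with $g\sim\cN(0,I)$. Thus $U_sG=\cN(\sqrt{1-s}\,\mu,(1-s)\Sigma+sI)$.

For $q=a\cdot x+\frac12x^\top Ax+\text{const}$ we have
\begin{equation}\label{eq:sd}
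\sd_G(q)^2=|\Sigma^{1/2}(a+A\mu)|^2+\tfrac12\|\Sigma^{1/2}A\Sigma^{1/2}\|_F^2
\end{equation}
and $\E_Gq-\E_Hq=a\cdot\mu+\frac12\langle A,\Sigma-I+\mu\mu^\top\rangle$. Also $2\KL(G\|H)=|\mu|^2+\sum_j(\lambda_j-1-\log\lambda_j)$, where the $\lambda_j$ are the eigenvalues of $\Sigma$. These formulas give the next fact. For part (b), note that $\|\Sigma-I+\mu\mu^\top\|_F^2\ge\|\Sigma-I\|_F^2-1$.

\begin{fact}\label{fact:param}
\begin{enumerate}
\item[(a)] $\Delta_H(G)=O(1+\KL(G\|H))$ and $\KL(G\|H)\le\Delta_H(G)^2/\lambda_H(G)$.
\item[(b)] Some quadratic with $\E_Hq=0$ and $\|q\|_H=1$ has $(\E_Gq)^2\ge\frac12(\Delta_H(G)^2-1)$.
\item[(c)] If $G$ is $B$-bounded relative to $H$, where $B\ge2$, then for all quadratics $\sd_G(q)$ and $\sd_H(q)$ agree within a factor $\poly(B)$, and $|\E_Gq-\E_Hq|\le\poly(B)\,\sd_H(q)$.
\end{enumerate}
\end{fact}

Sans-serif letters denote weighted Gaussians, such as $\sG_i=w_iG_i$ and $\sH_i=u_iH_i$. We define
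\[
\dist(\sG,\sH)=\|\log(\sH/\sG)\|_G,\qquad D(M,Q)^2=\sum_iw_i\,\dist(\sG_i,\sH_i)^2\quad\text{for }Q=\sum_{i\le k}\sH_i.
\]
Expanding the exponential and using Fact~\ref{fact:quad}(a) gives the following.

\begin{fact}\label{fact:near}
Let $\sG=vG$, $\sH=uH$ and $q=\log(\sH/\sG)$. Suppose that $\delta=\|q\|_G$ is below an absolute constant. Then $\|e^{\theta q}-1-\theta q\|_{L^4(G)}=O(\delta^2)$ for $0\le\theta\le1$. Consequently $|u/v-1|+\TV(G,H)=O(\delta)$, $h(\sG,\sH)=\Theta(\delta\sqrt v)$, and $\|p\|_H=\Theta(\|p\|_G)$ for every quadratic $p$.
\end{fact}

The next fact follows from the data processing inequality.

\begin{fact}\label{fact:change}
If $P(E)\ge1/2$ and $\KL(P\|P')\le B$, then $P'(E)\ge e^{-2B}/4$.
\end{fact}

\paragraph{Deterministic Conditions.}
Put $\alpha=w/2$ and $t=\Theta(\alpha^{-2}\log^2(1/\alpha))$, with a large enough constant. We call the bounded functions that we average over data \emph{test functions}, and scale them to take values in $[-1,1]$. Each is given by $d^{O(t)}$ real parameters and is evaluated by one of a fixed finite set of programs. These programs use $d^{O(t)}$ arithmetic operations, comparisons and exponentiations. We include an arbitrary affine change of the input among the parameters.

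A class of sets defined by such a program, with at most $N$ parameters and operations, has VC dimension $\poly(N)$ \cite[Theorem 8.14]{AB99}. So averages of test functions converge uniformly.

Call a multiset $S$ \emph{$\xi$-good} for a Gaussian $G$ if $|\E_Sf-\E_Gf|\le\xi$ for all test functions $f$, and $\|q\|_S^2\le2\|q\|_G^2$ for all quadratics $q$. A sample of size $d^{O(t)}/\xi^2$ is $\xi$-good with high probability. The second condition follows from the convergence of moments of order at most $4$.

In Theorem~\ref{thm:main}, let $S$ be the clean sample, $S_i$ its part drawn from $G_i$, and $T$ the corrupted sample. Put $\xi=\eps^3/(8d^2)$. With probability $0.999$, each $S_i$ has at least $\alpha n$ points and is $\xi$-good for $G_i$, and $|\E_Sf-\E_Mf|\le\xi$ for all test functions. We assume this from now on. In particular,
\begin{equation}\label{eq:data}
|\E_Tf-\E_Mf|\le3\eps\quad\text{for all test functions }f.
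\end{equation}
Since the conditions are uniform, we may reuse the sample freely.

\section{Robust Learning to Constant Accuracy}\label{sec:constant}

The goal of this section is the following lemma.

\begin{lemma}[Constant Accuracy]\label{lem:constant}
In the setting of Theorem~\ref{thm:main}, one can compute in time $2^{\poly(1/w)}\poly(n)$ a mixture $Q$ that, with probability $0.999$, has $k$ components and satisfies $D(M,Q)^2=O(\gamma w)$ after relabeling.
\end{lemma}

The algorithm has three subroutines, each running in time $\poly(n)$. The first finds a coarse estimate of one component.

\begin{definition}
Let $L=C_0\log(1/\alpha)$ and $s_0=\alpha^2/C_0$, for a large absolute constant $C_0$. We say that $H$ is a \emph{frame} for $G$ if $\Delta_H(G)\le L$ and $\lambda_H(G)\ge s_0$.
\end{definition}

\begin{proposition}[\textsc{Frame}; see Section~\ref{sec:list}]\label{prop:frame}
Let $T$ have $n$ points. Suppose it includes at least $0.99m$ points of a multiset of size $m\ge\alpha n$ that is $0.01$-good for $G$. Given $T$, a randomized algorithm returns a frame for $G$ with probability $2^{-\poly(1/\alpha)}$.
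\end{proposition}

Repeating this algorithm proves Theorem~\ref{thm:list}. In our setting it applies to every $G_i$, since $\eps\le\gamma w$. The second subroutine fits the density of $M$.

\begin{proposition}[\textsc{Fit}; see Section~\ref{sec:fit}]\label{prop:fit}
Suppose we are given $T$, a probability vector $u$ with $\sum_i|u_i-w_i|\le\gamma w$, and Gaussians $H_i$ with $\KL(G_i\|H_i)\le\poly(1/w)$. With probability $2^{-\poly(1/w)}$, a randomized algorithm returns frames $H_i'$ for the $G_i$ such that
\[
\KL(G_i\|H_i')\le\KL(G_i\|H_i)\ \text{ for all }i,\qquad h\Big(M,\sum_iu_iH_i'\Big)^2=O(\gamma w).
\]
\end{proposition}

The third reads a component off a density estimate.

\begin{proposition}[\textsc{Decode}; see Section~\ref{sec:decode}]\label{prop:decode}
Suppose we are given a mixture $Q$ with $h(M,Q)^2=O(\gamma w)$ and a frame for $G_i$. With probability $2^{-\poly(1/w)}$, a randomized algorithm returns $H'$ with $\KL(G_i\|H')=o(1)$.
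\end{proposition}

Finally, we need to compare the distances $h$ and $D$.

\begin{lemma}[Identifiability; see Section~\ref{sec:ident}]\label{lem:ident}
Let $M$ be as in Theorem~\ref{thm:main} and let $Q=\sum_j\sH_j$ be another mixture.
\begin{enumerate}
\item[(a)] If $Q$ has $k$ components and every $\dist(\sG_i,\sH_i)$ is below an absolute constant, then $D(M,Q)=O(h(M,Q))$.
\item[(b)] If $D(M,Q)^2=O(\gamma w)$, then $Q$ is $O(\gamma)$-clusterable.
\item[(c)] Suppose that $Q$ is $O(\gamma)$-clusterable, has weights at least $w/2$, and satisfies $h(M,Q)^2=O(\gamma w)$. Then $Q$ has $k$ components and $D(M,Q)^2=O(\gamma w)$ after relabeling.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:constant}]
One run consists of the following steps.
\begin{enumerate}
\item Guess $k\le1/w$, and guess $u$ from a grid so that $\sum_i|u_i-w_i|\le\gamma w$.
\item Run \textsc{Frame} $k$ times to get a frame for each $G_i$.
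\item Run \textsc{Fit}, and then run \textsc{Decode} for each $i$ on the result.
\item Run \textsc{Fit} again, starting from the decoded Gaussians, and output the mixture.
\end{enumerate}
With probability $2^{-\poly(1/w)}$ every step succeeds. Then the output $Q^*=\sum u_iH_i$ has $h(M,Q^*)^2=O(\gamma w)$ and $\KL(G_i\|H_i)=o(1)$. By Pinsker's inequality, $\log(\sH_i/\sG_i)$ is $o(1)$ with $G_i$-probability $1-o(1)$. Fact~\ref{fact:quad}(b) then gives $\dist(\sG_i,\sH_i)=o(1)$. By Lemma~\ref{lem:ident}(a,b), $Q^*$ is $C\gamma$-clusterable for an absolute constant $C$.

Make $2^{\poly(1/w)}$ runs, so that such a $Q^*$ appears with high probability. Discard the outputs that have a weight below $w/2$. Also discard those that are not $2C\gamma$-clusterable, using a sampling test that keeps all $C\gamma$-clusterable ones. Among the remaining outputs, return the $Q$ that minimizes the score
\[
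\max_{Q'}\E_Tf_{Q,Q'},\qquad f_{Q,Q'}=\frac{Q'-Q}{Q'+Q}.
\]

To analyze this, let $f=f_{Q^*,Q}$, $h_*=h(M,Q^*)$ and $\chi=\int(Q-Q^*)^2/(Q+Q^*)\ge h(Q,Q^*)^2$. Then $\E_{Q^*}f=-\chi/2$ and $\E_{Q^*}f^2\le\chi$. By Cauchy--Schwarz,
\[
|\E_Mf-\E_{Q^*}f|\le h_*\,\|f(\sqrt M+\sqrt{Q^*})\|_2\le h_*(2\sqrt\chi+h_*).
\]
With \eqref{eq:data}, this gives $\E_Tf\le-\chi/4+O(\gamma w)$. So $Q^*$ has score $O(\gamma w)$. Since $f_{Q,Q^*}=-f$, every $Q$ has score at least $h(Q,Q^*)^2/4-O(\gamma w)$. The returned mixture therefore has $h(M,Q)^2=O(\gamma w)$, and Lemma~\ref{lem:ident}(c) finishes the proof.
\end{proof}

\section{Toolkit: Guessing, Descent, and Low-Degree Approximation}\label{sec:tools}

Let $\Pi_Gf$ be the orthogonal projection of $f$ onto the quadratics in $L^2(G)$. The first lemma approximates it without any access to $G$. In this section $B\ge2$, we work in the coordinates of $H$, and the algorithms use $\poly(d,B)$ operations and evaluations of $f$.

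\begin{lemma}[Guessing a Projection]\label{lem:guess}
Given $H$, $B$ and $f:\R^d\to[-1,1]$, a randomized algorithm returns a quadratic $\hat q$ with the following property. For each fixed $G$ that is $B$-bounded relative to $H$, we have $\sd_H(\hat q-\Pi_Gf)\le1/B$ with probability $2^{-\poly(B)}$.
\end{lemma}

\begin{proof}
For a Gaussian $P$, let $a(P)$ and $A(P)$ be the gradient and Hessian at $0$ of $z\mapsto\E_{x\sim P}f(x+z)$. Their entries are inner products of $f$ with quadratics in $L^2(P)$, so they are unchanged if $f$ is replaced by $\Pi_Pf$. For $G=\cN(\mu,\Sigma)$ it follows that
\[
\Pi_Gf=(a(G)-A(G)\mu)\cdot x+\tfrac12x^\top A(G)x+\text{const}.
\]

Let $s=1/(2B)$ and $G'=\cN(\mu/\sqrt{1-s},\,I+(\Sigma-I)/(1-s))$. Then $G'$ is $2B$-bounded and $G=U_sG'$. So $G$ is the average of $K_y=\cN(\sqrt{1-s}\,y,sI)$ over $y\sim G'$. Likewise $a(G)$ and $A(G)$ are the averages of
\[
a(K_y)=s^{-1/2}\,\E[f(\sqrt{1-s}\,y+\sqrt s\,g)\,g],\qquad A(K_y)=s^{-1}\,\E[f(\sqrt{1-s}\,y+\sqrt s\,g)(gg^\top-I)].
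\]
By Bessel's inequality, $|a(K_y)|\le s^{-1/2}$ and $\|A(K_y)\|_F\le\sqrt2/s$. Given $y$, we can estimate both by sampling $g$.

The algorithm draws $y_1,\dots,y_{2m}$ from $H$, where $m=\poly(B)$. It lets $\hat a$ and $\hat A$ be the averages of these estimates over the first $m$ points. It lets $\hat\mu$ be $\sqrt{1-s}$ times the mean of the other $m$ points. It returns $(\hat a-\hat A\hat\mu)\cdot x+\frac12x^\top\hat Ax$.

Suppose that the $y_j$ were drawn from $G'$ instead. Then $|\hat a-a(G)|^2$, $\|\hat A-A(G)\|_F^2$ and $|\hat A(\hat\mu-\mu)|^2$ would all have expectation at most $\poly(B)/m$. For the last of these we use the bound on $\|\hat A\|_F$; the vector $\hat\mu-\mu$ itself need not be short. So the output would be accurate with probability at least $1/2$. The divergence between the two laws of $(y_j)$ is $2m\,\KL(G'\|H)\le\poly(B)$. Now apply Fact~\ref{fact:change}.
\end{proof}

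\begin{lemma}[Descent]\label{lem:descent}
Given $H$, $B$, $s\in[0,1)$ and $f:\R^d\to[-1,1]$, a randomized algorithm returns a Gaussian $H'$ with the following property. Fix $G$ and let $\tilde G=U_sG$. Suppose that
\[
\KL(G\|H)\le B,\qquad\lambda_H(\tilde G)\ge1/B,\qquad\E_{\tilde G}f-\E_Hf\ge1/B.
\]
Then $\KL(G\|H')\le\KL(G\|H)-1/\poly(B)$ with probability $2^{-\poly(B)}$.
\end{lemma}

\begin{proof}
Let $G^\theta$ be the Gaussian with the same mean and covariance as $(1-\theta)H+\theta\tilde G$. For $0\le\theta\le1$ it is $\poly(B)$-bounded relative to $H$. By the mean value theorem, $\frac{d}{d\theta}\E_{G^\theta}f\ge1/B$ at some $\theta_0$.

Let $q=\Pi_{G^{\theta_0}}f$. Since $\partial_\theta\log G^\theta$ is a quadratic, the derivative at $\theta_0$ is unchanged if we replace $f$ by $q$. But $\E_{G^\theta}q$ is affine in $\theta$. Hence $\E_{\tilde G}q-\E_Hq\ge1/B$. Also $\sd_{G^{\theta_0}}(q)\le1$.

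Apply Lemma~\ref{lem:guess} to $G^{\theta_0}$, with a polynomially larger $B$. By Fact~\ref{fact:param}(c), with probability $2^{-\poly(B)}$ we obtain $\hat q$ with $\E_{\tilde G}\hat q-\E_H\hat q\ge1/(2B)$ and $\sd_H(\hat q)\le\poly(B)$. Let $p(x)=\E\hat q(U_sx)-\E_H\hat q$. This quadratic has $\E_Hp=0$, $\E_Gp\ge1/(2B)$ and $\|p\|_H\le\poly(B)$.

Return $H'\propto He^{\beta p}$ for a small enough $\beta=1/\poly(B)$. By Fact~\ref{fact:quad}(a),
\[
\KL(G\|H')-\KL(G\|H)=-\beta\,\E_Gp+\log\E_He^{\beta p}\le-\frac\beta{2B}+O(\beta^2\|p\|_H^2)\le-\frac\beta{4B}.\qedhere
\]
\end{proof}

The last tool determines the exponent of $d$. It is proved in Appendix~\ref{app:lowdeg}.

\begin{lemma}[Low-Degree Approximation]\label{lem:lowdeg}
If $H$ is a frame for $G$, there is a polynomial $r$ of degree at most $t/2$ with $\|r\|_H\le1$ and $\|r-\sqrt{G/H}\|_H\le\gamma\alpha$.
\end{lemma}

\section{Analysis of the Three Subroutines}

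\subsection{Finding a Frame}\label{sec:list}

Say that a distribution $P$ \emph{contains} $G$ if $\E_Pf\ge\alpha(\E_Gf-0.1)$ for every test function $f$ with values in $[0,1]$. Test functions are closed under affine changes of the input. So if $P$ contains $G$, then $U_sP$ contains $U_sG$, in any coordinates. We first find a frame from a starting point of bounded divergence.

\begin{lemma}[\textsc{Reframe}]\label{lem:reframe}
Suppose we can sample from a distribution $P$ that contains $G$, and we are given $H$ with $\KL(G\|H)\le\poly(1/\alpha)$. With probability $2^{-\poly(1/\alpha)}$ we can find a frame $H'$ for $G$ with $\KL(G\|H')\le\KL(G\|H)$.
\end{lemma}

\begin{proof}
Guess whether $H$ is a frame, and stop if it is. Otherwise we will find $f$ with $\E_{\tilde G}f-\E_Hf\ge0.4$, where $\tilde G=U_{s_0}G$ in the coordinates of $H$. We then apply Lemma~\ref{lem:descent} and repeat. Each successful round lowers the divergence by $\poly(\alpha)$, so there are $\poly(1/\alpha)$ rounds.

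We first show that some square $p_0$ of degree at most $t$ satisfies
\begin{equation}\label{eq:witness}
\E_Hp_0\le\alpha/100,\qquad\tilde G(p_0\ge1)\ge0.9.
\end{equation}

Suppose that $\Delta_H(G)>L$. Fact~\ref{fact:param}(b) gives a quadratic with $\|q\|_H=1$ and $\|q\|_{\tilde G}\ge L/4$. By Fact~\ref{fact:quad}(b), $\tilde G(|q|\ge cL)\ge0.9$ for an absolute constant $c$. Take $p_0=(q/cL)^{2j}$ with $j=\lceil\log(100/\alpha)\rceil$. Then $\E_Hp_0\le(2j/cL)^{2j}\le\alpha/100$, as $C_0$ is large.

Otherwise $\Delta_H(G)\le L$ and $\lambda_H(G)<s_0$. Then $H$ is a frame for $\tilde G$, and $\tilde G$ has variance at most $2s_0$ along some unit vector. So some slab $E$ has $\tilde G(E)\ge0.99$ and $H(E)\le4\sqrt{s_0}$. Take $r$ from Lemma~\ref{lem:lowdeg} for $\tilde G$, and put $p_0=\alpha r^2/100$. The set $E'=E\cap\{p_0<1\}$ satisfies
\[
\tilde G(E')^{1/2}\le\|r\one_{E'}\|_H+\gamma\alpha\le(400\sqrt{s_0}/\alpha)^{1/2}+\gamma\alpha\le0.2.
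\]
This proves \eqref{eq:witness}.

The algorithm minimizes
\[
J(p)=\E_{U_{s_0}P}(1-p)_++4\,\E_Hp
\]
to within $\alpha/100$, over sums of squares $p$ of degree at most $t$ with $\E_Hp\le1$. In the Hermite basis this is a convex program over positive semidefinite matrices of trace at most $1$. The first term can be estimated uniformly from $d^{O(t)}$ samples.

Let $p$ be the solution. Since $J(0)=1$, we have $\E_Hp\le0.26$. So $p+p_0$ is feasible, and $J(p+p_0)\ge J(p)-\alpha/100$. This inequality gives
\[
\E_{U_{s_0}P}[(1-p)_+\one_{p_0\ge1}]\le4\,\E_Hp_0+\alpha/100\le\alpha/20.
\]
Since $U_{s_0}P$ contains $\tilde G$, the same function has mean at most $0.15$ under $\tilde G$. By \eqref{eq:witness}, $\E_{\tilde G}(1-p)_+\le0.25$. So $f=\min(p,1)$ has $\E_{\tilde G}f\ge0.75$ and $\E_Hf\le0.26$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:frame}]
Call the points of the good multiset \emph{inliers}. Any $T'\subseteq T$ that includes $0.95m$ inliers contains $G$. By Lemma~\ref{lem:reframe}, it suffices to find $R$ with $\KL(G\|R)\le\poly(1/\alpha)$.

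We maintain such a set $T'$, starting from $T$. Let $R$ be the Gaussian with the mean and covariance of $T'$, and write $G=\cN(\mu,\Sigma)$ in the coordinates of $R$. By containment and Fact~\ref{fact:quad}(b), every quadratic satisfies
\begin{equation}\label{eq:dominate}
\|q\|_G^2=O(1/\alpha)\,\|q\|_{T'}^2.
\end{equation}
For affine $q$, this shows that $R$ is nondegenerate and that $\Sigma+\mu\mu^\top\preceq O(1/\alpha)I$. By \eqref{eq:sd}, $\sd_G(q)=O(1/\alpha)\,\sd_R(q)$ for all quadratics.

Put $W=C_1\alpha^{-3/2}$, $K=C_2\alpha^{-2}$ and $\tau=\alpha^{C_3}$, choosing the large constants in this order. In each round, compute the quadratic $q$ with $\sd_R(q)=1$ that maximizes $\sd_{T'}(q)$. Then take one of three steps.
\begin{enumerate}
\item Suppose $\sd_{T'}(q)>K$, and every interval of length $2W$ misses more than $\alpha n/4$ of the values of $q$ on $T'$. Pick a random $x_0\in T'$ and keep the points with $|q(x)-q(x_0)|\le W$.
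\item Suppose $\sd_{T'}(q)>K$, and some interval $[a,a+2W]$ misses at most $\alpha n/4$ values. Delete one point, chosen with probability proportional to $(q(x)-a)^2$.
\item Suppose $\sd_{T'}(q)\le K$. Guess whether $\lambda_R(G)\ge\tau$, and if so return $R$. Otherwise run \textsc{Reframe} on $U_\tau T'$, starting from $R$, to get a frame $H$ for $U_\tau G$. Let $v$ be a unit direction of least variance of $H$, in the coordinates of $R$. Pick a random $x_0\in T'$ and keep the points with $|v\cdot(x-x_0)|\le1/2$.
\end{enumerate}

\emph{Step 1} occurs at most $4/\alpha$ times. By goodness and Markov's inequality, all but $\alpha m/1000$ inliers have $|q-\E_Gq|\le W/2$. Call the step lucky if $x_0$ is such an inlier. This has probability at least $\alpha/2$. Lucky steps of this kind remove at most $m/250$ inliers in total.

\emph{In Step 2}, the interval holds at least $0.7m$ inliers, so $|\E_Gq-a|\le2.5W$. Hence the inliers contribute at most $14mW^2$ to $\sum_{x\in T'}(q(x)-a)^2$, while the whole sum is at least $0.95mK^2$. An inlier is deleted with probability at most $15W^2/K^2\le\alpha/200$. There are at most $n$ such steps, so they remove at most $m/200$ inliers in expectation.

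\emph{In Step 3}, every quadratic with $\E_Rq=0$ has $\|q\|_{T'}\le K\|q\|_R$. So \eqref{eq:dominate} and Fact~\ref{fact:param}(b) give $\Delta_R(G)=O(K/\sqrt\alpha)$. If $\lambda_R(G)\ge\tau$, then $\KL(G\|R)\le\poly(1/\alpha)$ and we are done.

Otherwise the covariance $\Sigma_\tau$ of $U_\tau G$ has least eigenvalue in $[\tau,2\tau]$. Thus $\KL(U_\tau G\|R)\le\poly(1/\alpha)$ and Lemma~\ref{lem:reframe} applies. A frame satisfies $s_0\Sigma_H\preceq\Sigma_\tau\preceq(1+L)\Sigma_H$, and $\Sigma\preceq2\Sigma_\tau$. Therefore
\[
v^\top\Sigma v\le4(1+L)\tau/s_0.
\]
Call the step lucky if the guess is right, \textsc{Reframe} succeeds, and $|v\cdot(x_0-\mu)|\le1/4$. This has probability $2^{-\poly(1/\alpha)}$. A lucky step removes at most $32m\,v^\top\Sigma v$ inliers.

To count these steps, let $\ell=v\cdot(x-x_0)$. Then $\E_{T'}\ell^2\ge1$ and $\sd_{T'}(\ell^2)\le K\sd_R(\ell^2)\le2K\,\E_{T'}\ell^2$. By the Paley--Zygmund inequality, the step removes at least $|T'|/(9K^2)$ points. So it occurs $O(K^2/\alpha)$ times. For large $C_3$, these steps remove at most $m/100$ inliers in total.

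Now consider the process in which each occurrence of Step 1 or 3 is conditioned on being lucky. Stop it if fewer than $0.95m$ inliers remain. With probability at least $1/2$, Step 2 removes at most $m/100$ inliers, so the process is never stopped. Since every round removes a point or returns, it then returns a suitable $R$. We conditioned $\poly(1/\alpha)$ times, each time on an event of probability $2^{-\poly(1/\alpha)}$. So the actual algorithm succeeds with probability $2^{-\poly(1/\alpha)}$.
\end{proof}

\subsection{Fitting the Density}\label{sec:fit}

\begin{proof}[Proof of Proposition~\ref{prop:fit}]
Let $\eta=\gamma w$. In each round, first use Lemma~\ref{lem:reframe} with $P=T$ to make every $H_i$ a frame for $G_i$. Put $Q=\sum u_iH_i$. Guess whether $h(M,Q)^2\le C\eta$, for a large absolute constant $C$, and stop if so.

Otherwise consider the functions
\[
f=\frac{g-1}{g+1},\qquad g=\sum_i\frac{u_iH_i}{Q}\,p_i,
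\]
where each $p_i$ is a sum of squares of degree at most $t$ with $\E_{H_i}p_i\le1$. Then $|f|\le1$, and $f$ is concave and increasing in $g$. Since $\E_Qg\le1$, Jensen's inequality gives $\E_Qf\le0$. Maximize the concave function $\E_Tf$ of the $p_i$ to within $\eta$.

To bound the optimum, take $p_i=r_i^2$ from Lemma~\ref{lem:lowdeg}. The measure $M'=gQ=\sum u_ir_i^2H_i$ has $\|M'-M\|_1\le3\eta$. So for this choice
\[
\E_Mf\ge\int M'\,\frac{M'-Q}{M'+Q}-3\eta=\frac12\int\frac{(M'-Q)^2}{M'+Q}-O(\eta)\ge\frac14h(M,Q)^2-O(\eta).
\]
By \eqref{eq:data}, the computed $f$ also has $\E_Mf\ge\frac14h(M,Q)^2-O(\eta)\ge2\eta$. Hence
\[
\sum_iu_i(\E_{G_i}f-\E_{H_i}f)\ge\E_Mf-\eta-\E_Qf\ge\eta.
\]
Guess an $i$ with $\E_{G_i}f-\E_{H_i}f\ge\eta$, and apply Lemma~\ref{lem:descent} to $H_i$ with $s=0$.

In a successful round no divergence increases, and $\sum_i\KL(G_i\|H_i)$ drops by $\poly(w)$. So there are $\poly(1/w)$ rounds.
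\end{proof}

\subsection{Decoding a Component}\label{sec:decode}

\begin{proof}[Proof of Proposition~\ref{prop:decode}]
Write $G=G_i$ and let $H$ be the frame. We have $\E_G[1-\pi_i]\le\gamma$ and $\E_G(\sqrt{Q/M}-1)^2\le h(M,Q)^2/w_i=O(\gamma)$. By Markov's inequality,
\begin{equation}\label{eq:isolated}
\log Q=\log G+\log w_i+o(1)\quad\text{outside a set of $G$-measure }o(1).
\end{equation}

We maintain a quadratic $p$ and a number $\beta$ such that $r=\log G-p$ has $\sd_G(r)\le\beta$. At the start, $p=\log H$ and $\beta=\poly(1/w)$. We show how to halve $\beta$ as long as it exceeds a suitable $\beta_0=o(1)$.

Let $Z=\log Q-p$ and draw $x_0\sim H$. With $G$-probability at least $1/2$, a point satisfies \eqref{eq:isolated} and has $|r-\E_Gr|\le2\beta$. By Fact~\ref{fact:change}, $x_0$ is such a point with probability $2^{-\poly(1/w)}$. In that case the quadratic $r_0=r+\log w_i-Z(x_0)$ has $\|r_0\|_G\le4\beta$.

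Let $F$ be $Z-Z(x_0)$ clipped to $[-C\beta,C\beta]$. Clipping $r_0$ to this interval changes it by $O(\beta/C)$ in $L^2(G)$, by the fourth moment bound in Fact~\ref{fact:quad}(a). Together with \eqref{eq:isolated}, this gives
\[
\|F-r_0\|_G\le O(\beta/C)+o(1)\cdot C\beta+o(1)\le\beta/4.
\]
Here $C$ is a large absolute constant, $\gamma$ is small, and $\beta\ge\beta_0$. Hence $\sd_G(\Pi_GF-r)\le\beta/4$. Apply Lemma~\ref{lem:guess} to $F/(C\beta)$ and rescale. With probability $2^{-\poly(1/w)}$ we get $\hat q$ with $\sd_G(\hat q-\Pi_GF)\le\beta/4$. Replace $p$ by $p+\hat q$.

After $O(\log(1/w))$ rounds, $\sd_G(r)=o(1)$. Return $H'\propto e^p=Ge^{-r}$. By Fact~\ref{fact:quad}(a), $\KL(G\|H')=\log\E_Ge^{-(r-\E_Gr)}=o(1)$.
\end{proof}

\section{From Small Hellinger Distance to Small Parameter Distance}\label{sec:ident}

In this section we prove Lemma~\ref{lem:ident}. The \emph{cell} of $\sG_i$ is $A_i=\{\pi_i>1/2\}$. The cells are disjoint, and
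\begin{equation}\label{eq:cell}
\sG_i(A_i^c)+(M-\sG_i)(A_i)\le2\gamma w_i.
\end{equation}
Deleting components only increases the posteriors of the others.

\begin{lemma}\label{lem:variance}
Let $M_1=\sum_i\sG_i$ be a sum of some components of an $O(\gamma)$-clusterable mixture, and let $\pi_i=\sG_i/M_1$. Let the functions $\rho_i$ satisfy $\|\rho_i\|_{L^4(G_i)}=O(\|\rho_i\|_{G_i})$. Put $\bar\rho=\sum_i\pi_i\rho_i$ and $V=\sum_i\pi_i\rho_i^2-\bar\rho^2$. Then
\[
\int VM_1=O(\sqrt\gamma)\sum_iw_i\|\rho_i\|_{G_i}^2.
\]
\end{lemma}

\begin{proof}
We have $V=\sum_{i<j}\pi_i\pi_j(\rho_i-\rho_j)^2\le2\sum_i\pi_i(1-\pi_i)\rho_i^2$. So the integral is at most $2\sum_iw_i\E_{G_i}[(1-\pi_i)\rho_i^2]$. Apply Cauchy--Schwarz to each term.
\end{proof}

\begin{lemma}\label{lem:local}
Let $M_1$ be as above and let $Q_1=\sum_i\sH_i$. Let $\Omega\subseteq\R^d$. Suppose that all $\dist(\sG_i,\sH_i)$ and all $G_i(\Omega^c)$ are below an absolute constant. Then
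\[
\sum_ih(\sG_i,\sH_i)^2=O(1)\int_\Omega\big(\sqrt{M_1}-\sqrt{Q_1}\big)^2.
\]
\end{lemma}

\begin{proof}
Let $\rho_i=\sqrt{\sH_i/\sG_i}-1$. These satisfy the hypothesis of Lemma~\ref{lem:variance}, by Fact~\ref{fact:near}. The left side equals $X=\sum_iw_i\|\rho_i\|_{G_i}^2$.

Pointwise, $Q_1/M_1=(1+\bar\rho)^2+V$, so $|\sqrt{Q_1/M_1}-1-\bar\rho|\le\sqrt V$. Hence
\[
\sum_i\pi_i\rho_i^2=\bar\rho^2+V\le2\big(\sqrt{Q_1/M_1}-1\big)^2+3V.
\]
Integrate against $M_1$ over $\Omega$. The left side gives at least $X/2$, by Cauchy--Schwarz on $\Omega^c$. The term $3V$ gives $o(1)X$, by Lemma~\ref{lem:variance}.
\end{proof}

The global statement needs one more idea. We use Nazarov's form of Tur\'an's lemma \cite{Naz93}: if $p$ is a trigonometric polynomial of degree $2$, $I$ is an interval, and $E\subseteq I$ has positive measure, then $\sup_I|p|\le O(|I|/|E|)^4\sup_E|p|$.

\begin{lemma}\label{lem:circle}
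Let $G$ be a Gaussian and let $q_1,\dots,q_m$ be quadratics. Call $x$ \emph{clean} if $|q_j(x)|\le\kappa$ for one index $j=j(x)$, and $q_{j'}(x)<-1$ for all other indices. If $\kappa$ is below an absolute constant and $G(\text{clean})\ge1-\kappa$, then $\|q_j\|_G=O(\kappa)$ for some $j$.
\end{lemma}

\begin{proof}
Assume $G=\cN(0,I)$ and draw independent $x,x'\sim G$. Every point $x(\theta)=x\cos\theta+x'\sin\theta$ has law $G$. So with probability $1-O(\kappa)$, both $x$ and $x'$ are clean, and so are at least half of the angles $\theta$. We claim that $j(x)=j(x')$ in this event.

Suppose not. Then no $q_j$ has $|q_j(x(\theta))|<1$ for all $\theta$. For a clean angle with index $j$, consider the maximal open arc around it on which $|q_j(x(\theta))|<1$. The supremum of $|q_j|$ on this arc is $1$, and $|q_j|\le\kappa$ at every clean angle in it. By Nazarov's inequality, clean angles make up an $O(\kappa^{1/4})$-fraction of the arc.

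There are finitely many such arcs, and they cover the clean angles. A minimal subcover covers no angle more than twice. So the clean angles have measure $O(\kappa^{1/4})$, which is a contradiction.

Thus $j(x)=j(x')$ with probability at least $1/2$. It follows that some $j$ has $G(|q_j|\le\kappa)\ge1/2$. Now apply Fact~\ref{fact:quad}(b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ident}]
Part (a) is Lemma~\ref{lem:local} with $\Omega=\R^d$, together with Fact~\ref{fact:near}. For (b), inequalities \eqref{eq:transfer} and \eqref{eq:cell} give
\[
\sH_i(A_i^c)+(Q-\sH_i)(A_i)\le4\gamma w_i+2\sum_jh(\sG_j,\sH_j)^2=O(\gamma u_i).
\]
The left side is at least $\int\min(\sH_i,Q-\sH_i)$, which proves (b).

For (c), call $\sG_i$ and $\sH_j$ \emph{matched} if $\dist(\sG_i,\sH_j)\le\delta$, where $\delta$ is a small absolute constant. Distinct components of one mixture lie mostly in disjoint cells, so each component has at most one match. By (a), it suffices to show that all components are matched.

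Suppose not. Write $M=M_1+M'$ and $Q=Q_1+Q'$, where the primes collect the unmatched components. Let $W\ge w/2$ be the total mass of $M'+Q'$. Then $h(M,Q)^2=O(\gamma W)$. We first show that
\begin{equation}\label{eq:unmatched}
h(M',Q')^2=O(\gamma W).
\end{equation}

Let $A$ be the union of the cells of the unmatched components of $M$. Define $B$ in the same way for $Q$, and let $\Omega=(A\cup B)^c$. By \eqref{eq:cell}, $(M'+Q')(\Omega)=O(\gamma W)$. Hence $\int_\Omega(\sqrt{M_1}-\sqrt{Q_1})^2=O(\gamma W)$. A matched $G_i$ gives mass $O(\gamma+\delta)$ to $A\cup B$, because it and its partner lie mostly in their own cells. So Lemma~\ref{lem:local} applies and gives $h(M_1,Q_1)^2=O(\gamma W)$.

By \eqref{eq:cell} again, $M_1(A)$ and $Q_1(B)$ are $O(\gamma W)$. By \eqref{eq:transfer}, $(M_1+Q_1)(A\cup B)=O(\gamma W)$. So $M'$ and $Q'$ are both negligible on $\Omega$. On $A\cup B$ they differ negligibly from $M$ and $Q$. This proves \eqref{eq:unmatched}. In particular, $M'$ has mass at least $W/3$.

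Let $\kappa=\gamma^{1/3}$. Choose an unmatched $i$ with probability proportional to $w_i$, and draw $x\sim G_i$. With probability $1-O(\kappa)$, the following all hold at $x$:
\[
\sG_i\ge(1-\kappa)M',\qquad|\sqrt{Q'/M'}-1|\le\kappa,\qquad\sH_j\ge(1-\kappa)Q'\ \text{ for some unmatched }j.
\]
The first follows from the clusterability of $M$ and Markov's inequality. The second follows from \eqref{eq:unmatched}. The third follows from the clusterability of $Q$, using \eqref{eq:transfer} and \eqref{eq:unmatched} to pass from $Q'$ to $M'$.

Fix an $i$ for which the three conditions hold with probability $1-O(\kappa)$. Apply Lemma~\ref{lem:circle} to the quadratics $q_j=\log(\sH_j/\sG_i)$ for unmatched $j$. It gives $\dist(\sG_i,\sH_j)=O(\kappa)\le\delta$ for some $j$. This contradicts the fact that $\sG_i$ is unmatched.
\end{proof}

\section{Reduction to Constant Accuracy and Proof of Main Theorem}\label{sec:main}

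The overlap of the clusters may be much larger than $\eps$, so we cannot treat misclassified points as outliers. Instead we robustly estimate the score of the whole mixture.

A multiset $S$ is \emph{$(\eps,\beta)$-stable} about $m$, where $\beta\ge\eps$, if every $S'\subseteq S$ with $|S'|\ge(1-\eps)|S|$ satisfies
\[
|\E_{S'}x-m|\le\beta,\qquad\|\E_{S'}(x-m)(x-m)^\top-I\|\le\beta^2/\eps.
\]

\begin{fact}[{\cite[Theorem 1.3]{DKP20}}]\label{fact:stable}
There is an absolute constant $C$ with the following property. Given a small enough $\eps$ and an $\eps$-corruption of a multiset that is $(C\eps,\beta)$-stable about $m$, a polynomial-time algorithm returns $\hat m$ with $|\hat m-m|=O(\beta)$.
\end{fact}

Put $\eps'=\eps/w$ and $\zeta=\eps'\log(1/\eps')$. In this section $Q=\sum\sH_i$ is the current mixture, and $\pi_i=\sH_i/Q$ are its posteriors. For a tuple of quadratics $q=(q_i)$, write
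\[
\bar q=\sum_i\pi_iq_i,\qquad\|q\|^2=\sum_iu_i\|q_i\|_{H_i}^2.
\]
Let $q_i^*=\log(\sG_i/\sH_i)$. We will always have $D(M,Q)^2=O(\gamma w)$. So $Q$ is $O(\gamma)$-clusterable by Lemma~\ref{lem:ident}(b), and Lemma~\ref{lem:variance} gives
\begin{equation}\label{eq:fisher}
\tfrac12\|q\|^2\le\|\bar q\|_Q^2\le\|q\|^2.
\end{equation}

\begin{proposition}\label{prop:refine}
Suppose we are given $Q$ and $\delta=O(\sqrt\gamma)$ with $D(M,Q)\le\delta\sqrt w$. In time $\poly(n)$ we can find a mixture $Q^+$ with $D(M,Q^+)=O(\delta^2+\zeta+\sqrt{\eps'\delta})\sqrt w$.
\end{proposition}

\begin{proof}
By Fact~\ref{fact:near}, $\|q^*\|=O(\delta\sqrt w)$ and $\|q_i^*\|_{H_i}=O(\delta)$. Since $M/Q=\sum_i\pi_ie^{q_i^*}$, the same fact and Jensen's inequality give
\begin{equation}\label{eq:linear}
\|M/Q-1-\overline{q^*}\|_Q=O(\delta^2\sqrt w),\qquad\|M/Q-1\|_Q=O(\delta\sqrt w).
\end{equation}

The functions $\bar q$ form a linear space that includes the constants. Let $\psi=(\psi_1,\dots,\psi_N)$ be an $L^2(Q)$-orthonormal basis of its mean-zero part, where $N\le4d^2/w$. By \eqref{eq:fisher} the relevant Gram matrix is well conditioned, so we can compute $\psi$ by sampling from $Q$.

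Let $m=\E_M\psi$. Then $m\cdot\psi$ is the projection of $M/Q-1$ onto this space. By \eqref{eq:linear}, it is within $O(\delta^2\sqrt w)$ of $\overline{q^*}$, and $|m|=O(\delta\sqrt w)$. We now estimate $m$ robustly.

For a unit vector $v$, write $f=v\cdot\psi=\bar q$. Then $\|q\|^2\le2$ and $\|q_i\|_{H_i}^2\le4/w$. For $p\ge2$, Fact~\ref{fact:quad}(a) gives
\[
\E_Q|f|^p\le\sum_iu_i\,p^p\|q_i\|_{H_i}^p\le w(2p/\sqrt w)^p.
\]
By \eqref{eq:linear} and Cauchy--Schwarz, $\E_M|f|^p\le2w(4p/\sqrt w)^p$ and $\E_Mf^2=1+O(\delta)$. Take $p=\log(1/\eps')$ and $\theta=4ep/\sqrt w$. Then
\begin{equation}\label{eq:tail}
\E_M[f^2\one_{|f|>\theta}]\le\theta^2\,\E_M|f/\theta|^p\le2\eps\theta^2.
\end{equation}
So an event of probability $O(\eps)$ contributes $O(\eps\theta)$ to $\E_M|f|$ and $O(\eps\theta^2)$ to $\E_Mf^2$.

Let $\psi'$ equal $\psi$ when $|\psi|^2\le2N/\eps$, and $0$ otherwise. The two differ with $M$-probability at most $\eps$. For $f'=v\cdot\psi'$, the functions $f'$, $f'^2$ and $f'^2\one_{|f'|>\theta}$ are test functions scaled by at most $2N/\eps\le\eps/\xi$. So on the clean sample $S$, uniformly in $v$,
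\[
\E_Sf'=v\cdot m+O(\eps\theta),\qquad\E_Sf'^2=1+O(\delta+\eps\theta^2),\qquad\E_S[f'^2\one_{|f'|>\theta}]=O(\eps\theta^2).
\]
The third bound shows that the first two survive the removal of any $C\eps$-fraction of $S$. Centering at $m$ changes the second moment by $O(\delta)$. Hence $\psi'(S)$ is $(C\eps,\beta)$-stable about $m$, with
\[
\beta=O(\eps\theta+\sqrt{\eps\delta})=O(\zeta+\sqrt{\eps'\delta})\sqrt w.
\]

Apply Fact~\ref{fact:stable} to $\psi'(T)$ to get $\hat m$. Let $\hat q$ be the tuple with $\overline{\hat q}=\hat m\cdot\psi$. By \eqref{eq:fisher}, $\|\hat q-q^*\|=O(\delta^2\sqrt w+\beta)$. Replace each $\sH_i$ by $\sH_ie^{\hat q_i}=\sG_ie^{\hat q_i-q_i^*}$. By Fact~\ref{fact:near}, the new value of $D$ is $O(\|\hat q-q^*\|)$. The total mass is now $1+O(D)$, so normalizing increases $D$ by at most a constant factor.
\end{proof}

One more step removes the logarithm from the error in the weights.

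\begin{lemma}\label{lem:weights}
Given $Q$ with $D(M,Q)^2=O(\eps)$, we can estimate the weights to $\ell_1$ error $O(\eps)$ in time $2^{O(k)}\poly(n)$.
\end{lemma}

\begin{proof}
Let $B_i$ be the cells of $Q$. Pointwise, $|\bar q|\ge\sum_i\pi_i|q_i|(1-2\cdot\one_{B_i^c})$. By Cauchy--Schwarz and Fact~\ref{fact:quad}(a),
\[
\E_Q|\bar q|\ge\tfrac12\sum_iu_i\E_{H_i}|q_i|.
\]
Let $\varphi$ be the convex function with $\varphi(0)=0$ whose derivative at $y$ is $y$ clipped to $[-4,4]$. Then $\varphi(y)\ge4|y|-8$. For $b\in\{\pm1\}^k$, define
\[
\Phi(q)=\E_Q\varphi(\bar q)-\sum_ib_iu_i\E_{H_i}q_i\ \ge\ \sum_iu_i\E_{H_i}|q_i|-8.
\]
This function is convex, its gradient is $1$-Lipschitz for $\|\cdot\|$, and $\Phi(0)=0$. Its minimizer therefore has norm $O(1/\sqrt w)$. In polynomial time we can find $q$ with $\|\nabla\Phi(q)\|\le\eps$.

Put $f=\varphi'(\bar q)$, so that $|f|\le4$. Evaluating the gradient in the direction $q^*$ gives
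\[
\sum_i\int f\,\sH_iq_i^*=\sum_ib_i\int\sH_iq_i^*+O(\eps).
\]
By Fact~\ref{fact:near}, $\sum_i\|\sG_i-\sH_i-\sH_iq_i^*\|_1=O(D^2)=O(\eps)$. With \eqref{eq:data}, we obtain
\[
\E_Tf-\E_Qf=\sum_ib_i(w_i-u_i)+O(\eps).
\]
So we know $\sum_ib_iw_i$ to within $O(\eps)$ for every $b$. A linear program finds a probability vector consistent with all these estimates. Any such vector is within $O(\eps)$ of $(w_i)$ in $\ell_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:constant} gives $Q$ with $D(M,Q)\le\delta\sqrt w$ and $\delta=O(\sqrt\gamma)$. Proposition~\ref{prop:refine} halves $\delta$ as long as $\delta$ exceeds a large constant times $\zeta$. After $O(\log(1/\eps))$ applications, $D(M,Q)=O(\zeta\sqrt w)$. By Fact~\ref{fact:near}, $\TV(G_i,H_i)=O(\zeta)$ for every $i$. Finally, $w\zeta^2=\eps\,\eps'\log^2(1/\eps')=O(\eps)$, so Lemma~\ref{lem:weights} gives the weights.
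\end{proof}

\section{A Nearly Matching Statistical Query Lower Bound}\label{sec:sq}

In this section $k\to\infty$, and hidden constants may depend on $\kappa$ and $C$. Let $\phi$ be the standard Gaussian density, and let $\mathrm h_n$ be the orthonormal Hermite polynomials. The lower bound comes from a three-dimensional example, whose points we write as $(z,y)\in\R^2\times\R$.

\begin{proposition}\label{prop:hard}
For all large $k$ there are an even $t\ge7k^{2-\kappa}$ and distributions $A,B$ on $\R^2\times\R$ with $\TV(A,B)\le k^{-C}$ such that:
\begin{enumerate}
\item $A$ is a mixture of $k$ two-dimensional Gaussians with weights in $[\frac1{2k},\frac2k]$. They lie on distinct planes of the form $y=\ell(z)$, with $\ell$ linear.
\item Under $B$, the conditional laws $B_z$ of $y$ given $z$ are supported in one bounded interval. Each of them matches the first $t$ moments of $\cN(0,1)$.
\end{enumerate}
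\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:sq}]
Apply $U_s$ to the coordinate $y$ in both $A$ and $B$, for a tiny $s>0$. This preserves the matching moments and does not increase $\TV(A,B)$. The components of $A$ become nondegenerate, and their overlaps tend to $0$ with $s$. Now $B_z/\phi=1+\sum_{n>t}c_n(z)\mathrm h_n$, where $\sum_nc_n(z)^2\le\Xi$ for some $\Xi$ that does not depend on $z$ or $d$.

For a unit vector $v\in\R^{d-2}$, let $P_v$ be the law of $(z,x)$ in which $(z,v\cdot x)\sim B$ and the part of $x$ orthogonal to $v$ is an independent standard Gaussian. Define $M_v$ from $A$ in the same way. Then $M_v$ is a mixture as in the theorem, and $\TV(P_v,M_v)\le k^{-C}$. Let $P_0$ have the same law of $z$ as $B$, with $x\sim\cN(0,I)$ independent of $z$. Then
\[
\E_{P_0}\Big[\Big(\frac{P_v}{P_0}-1\Big)\Big(\frac{P_{v'}}{P_0}-1\Big)\Big]=\E_z\sum_{n>t}c_n(z)^2(v\cdot v')^n\le\Xi\,|v\cdot v'|^t.
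\]

Take $2^{\Omega(d^{1/3})}$ unit vectors with pairwise inner products at most $d^{-1/3}$ in absolute value; random vectors work. Let $\tau=d^{-t/7}$. Suppose that a query $f$ has $\E_{P_v}f-\E_{P_0}f>\tau$ for $m$ of these vectors. Cauchy--Schwarz gives $m^2\tau^2\le m\Xi+m^2\Xi d^{-t/3}$, so $m\le2\Xi/\tau^2$ for large $d$. The same holds for $-f$.

Fix the randomness of an algorithm that makes fewer than $2^{d^{1/4}}$ queries of tolerance at least $\tau$. Answer each query by its expectation under $P_0$. These answers are valid for all but an $o(1)$ fraction of the vectors $v$, as $d\to\infty$.

The output is correct for at most one $v$. Indeed, given $z$, the variable $v\cdot x$ has variance $s$ under a component of $M_v$, and variance at least $1/2$ under a component of any other $M_{v'}$. For small $s$, such components are at distance more than $0.8$. So the algorithm succeeds with probability $o(1)$ on a random $v$.
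\end{proof}

We turn to the construction. Fix large integers $a\ge14$ and $J$. Define $\rho$ by $k=\rho^{2+a/2}$, let $t$ be the largest even integer at most $\rho^a$, and let $\Lambda=\log\rho$. Choose $a$ so that $t\ge7k^{2-\kappa}$, and then $J$ so that $4\rho^{-J}\le k^{-C}$. For $u\in\R^2$ put
\[
\Gamma(u)=\frac{\rho+u_1}{r}\,\phi(r-\rho)\,\phi(u_2),\qquad r=|(\rho+u_1,u_2)|.
\]
Since $\partial r/\partial u_1=(\rho+u_1)/r$, the pair $(r-\rho,u_2)$ has a standard Gaussian density under $\Gamma$ near the origin. The density $\Gamma$ is not itself Gaussian, but a few Gaussians approximate it very well.

\begin{lemma}[See Appendix~\ref{app:few}]\label{lem:few}
There are $O(1)$ Gaussians $\Gamma_\ell$ on $\R^2$, with means $o(1)$ and covariances $(1-o(1))I$, and weights $W_\ell=\Omega(1)$ summing to $1$, such that $\sum_\ell W_\ell\Gamma_\ell(u)\le(1+\rho^{-J})\Gamma(u)$ for $|u|\le4\Lambda$.
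\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:hard}]
Choose integers $N_\ell=W_\ell k+O(1)$ summing to $k$. For each $\ell$, take $N_\ell$ equally spaced angles $\theta_{\ell j}$, with offsets chosen so that all $k$ angles are distinct. Component $(\ell,j)$ has weight $W_\ell/N_\ell$. To sample from it, draw $u\sim\Gamma_\ell$, let $z$ be the rotation of $(\rho+u_1,u_2)$ by $\theta_{\ell j}$, and let $y=u_2$. This defines $A$, and item 1 holds.

Let $\nu(z)$ be the probability density proportional to $\phi(|z|-\rho)/|z|$ on the annulus $||z|-\rho|\le\Lambda$. Fix $z$ in the annulus and let $r=|z|$. Then $\nu(z)\ge\phi(r-\rho)/(2\pi r)\ge e^{-\Lambda^2}$. Put $\omega_{\ell j}=\arg z-\theta_{\ell j}$ and $u(\omega)=(r\cos\omega-\rho,\ r\sin\omega)$. Above $z$, component $(\ell,j)$ has an atom at $y=r\sin\omega_{\ell j}$, with density $(W_\ell/N_\ell)\Gamma_\ell(u(\omega_{\ell j}))$ in $z$.

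We localize to small angles. With $n_0=\lceil\rho^7\rceil$, let
\[
\chi(\omega)=\Pr\big[\mathrm{Bin}(n_0,\cos^2(\omega/2))\ge n_0\cos^2(3\Lambda/4\rho)\big].
\]
This is a trigonometric polynomial of degree $n_0$ with values in $[0,1]$. By Hoeffding's inequality, $\chi\ge1-e^{-\rho^3}$ for $|\omega|\le\Lambda/\rho$, and $\chi\le e^{-\rho^3}$ for $2\Lambda/\rho\le|\omega|\le\pi$. Let $A_z$ be the measure on $\R$ formed by the atoms above $z$, each multiplied by $\chi(\omega_{\ell j})$. We claim that every polynomial $p\ge0$ of degree at most $t$ satisfies
\begin{equation}\label{eq:quadrature}
\int p\,dA_z\le(1+2\rho^{-J})\,\nu(z)\,\E_\phi p.
\end{equation}

Assume $\E_\phi p=1$. Since $p$ is a sum of two squares, $|p(y)|\le\sum_{n\le t/2}|\mathrm h_n(y)|^2$ for all complex $y$. Cauchy's estimate for the generating function gives $|\mathrm h_n(y)|=O(n+1)e^{\sqrt n|y|}$. For real $y$, Cram\'er's inequality gives $|\mathrm h_n(y)|\le2e^{y^2/4}$. Define
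\[
\Theta_\ell(\omega)=\chi(\omega)\,\Gamma_\ell(u(\omega))\,p(r\sin\omega).
\]
This function is entire and $2\pi$-periodic. On the strip $|\mathrm{Im}\,\omega|\le1$ it is bounded by $\exp(O(\rho^7+\rho^2+\rho\sqrt t))=\exp(O(k/\rho))$. So its $n$-th Fourier coefficient is at most $\exp(O(k/\rho)-|n|)$. Its average over the $N_\ell=\Omega(k)$ equally spaced angles $\omega_{\ell j}$ therefore differs from its mean by $e^{-\Omega(k)}$.

In the mean, the angles $|\omega|>2\Lambda/\rho$ contribute at most $O(t)e^{2\rho^2-\rho^3}$, by Cram\'er's inequality. For the other angles $|u(\omega)|\le4\Lambda$, so Lemma~\ref{lem:few} applies. Up to an error $o(\rho^{-J}\nu(z))$, we get
\[
\int p\,dA_z\le\frac{1+\rho^{-J}}{2\pi}\int_{|\omega|\le2\Lambda/\rho}\phi(r-\rho)\,\phi(r\sin\omega)\,p(r\sin\omega)\cos\omega\,d\omega\le(1+\rho^{-J})\frac{\phi(r-\rho)}{2\pi r}.
\]
The last step substitutes $y=r\sin\omega$. This proves \eqref{eq:quadrature}.

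Let $A_z'=(1-3\rho^{-J})A_z/\nu(z)$, and let $\mathcal L_z(p)=\E_\phi p-\int p\,dA_z'$ for $\deg p\le t$. By \eqref{eq:quadrature},
\[
\rho^{-J}\,\E_\phi p\le\mathcal L_z(p)\le\E_\phi p\quad\text{for all }p\ge0.
\]
The functionals satisfying these inequalities form a compact set. It lies in the interior of the dual cone of the nonnegative polynomials. That dual cone is the closure of the cone generated by point evaluations, so finitely many evaluations generate a cone containing the compact set. Hence each $\mathcal L_z$ is integration against a nonnegative measure $A_z''$ on one fixed finite set. Choosing the solution of least norm makes $A_z''$ measurable in $z$.

Put $B_z=A_z'+A_z''$, and let $B$ draw $z\sim\nu$ and then $y\sim B_z$. Item 2 holds by construction. A draw from $A$ with $|u|\le\Lambda/2$ lies above the annulus and has $|\omega|\le\Lambda/\rho$. Such draws have probability $1-e^{-\Omega(\Lambda^2)}$. The measure $B$ dominates $(1-3\rho^{-J})(1-e^{-\rho^3})$ times this part of $A$. So $\TV(A,B)\le4\rho^{-J}$.
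\end{proof}

\appendix
\section{Omitted Proofs}

\subsection{Proof of Lemma~\ref{lem:lowdeg}}\label{app:lowdeg}

Take coordinates of $H$ in which the covariance of $G$ is diagonal. Then $\sqrt{G/H}$ is a product of univariate functions, each of norm $1$. Consider one coordinate, in which $G=\cN(\mu,\lambda)$. Its factor is proportional to $\cN(m,1+b)/\phi$, where
\[
m=\frac\mu{1+\lambda},\qquad b=\frac{\lambda-1}{\lambda+1}.
\]
The Hermite coefficients $c_n$ of $\cN(m,1+b)/\phi$ satisfy $\sum_nc_nz^n/\sqrt{n!}=e^{mz+bz^2/2}$. So $\rho^{n/2}c_n$ are the coefficients for the parameters $(\sqrt\rho\,m,\rho b)$. When $\rho|b|<1$, Parseval's identity and a Gaussian integral give
\[
F(\rho):=\sum_n\rho^nc_n^2=(1-\rho^2b^2)^{-1/2}\exp\Big(\frac{\rho m^2}{1-\rho b}\Big).
\]

Since $s_0\le\lambda\le1+L\le1/s_0$, we have $1-|b|\ge s_0$. For $1\le\rho\le1+s_0/2$, it follows that $1-\rho|b|\ge(1-|b|)/2$ and $1-\rho b\ge1/(1+\lambda)$. Hence
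\[
(\log F)'(\rho)=\frac{\rho b^2}{1-\rho^2b^2}+\frac{m^2}{(1-\rho b)^2}\le\frac{3(\lambda-1)^2}{s_0}+\mu^2.
\]
The sum of the right side over all coordinates is at most $3L^2/s_0$.

Let $r_n$ be the Hermite component of $\sqrt{G/H}$ of total degree $n$. The sum $\sum_n\rho^n\|r_n\|_H^2$ is the product of $F(\rho)/F(1)$ over the coordinates. Therefore
\[
\sum_n(1+s_0/2)^n\|r_n\|_H^2\le e^{3L^2/2}.
\]
Truncate at degree $O((L^2+\log(1/\gamma\alpha))/s_0)=O(\alpha^{-2}\log^2(1/\alpha))$. The result has norm at most $1$ and error at most $\gamma\alpha$. \qed

\subsection{Proof of Lemma~\ref{lem:few}}\label{app:few}

Let $\phi_2$ be the standard Gaussian density on $\R^2$. Expanding $r$ in powers of $1/\rho$ gives $\log(\Gamma/\phi_2)=\sum_{j\ge1}\rho^{-j}P_j(u)$, with polynomials $P_j$ of degree at most $j+2$. Hence, for $|u|\le4\Lambda$,
\[
\Gamma/\phi_2=g+O(\rho^{-J-1}\Lambda^{O(1)}),\qquad g=1+\sum_{j=1}^J\rho^{-j}g_j,
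\]
where the $g_j$ are fixed polynomials of degree at most $3j$. On this region $g=1+o(1)$.

Let $\lambda=\rho^{-1/4}$. Obtain $\tilde g$ from $g$ by multiplying its Hermite component of degree $n$ by $\lambda^{-n}$, for each $n$. All coefficients of $\tilde g-1$ are $O(\rho^{-1/4})$. Fix a product Gauss--Hermite rule that is exact up to degree $7J+4$, with nodes $\xi_\ell\in\R^2$ and weights $c_\ell>0$. Put
\[
W_\ell=c_\ell\,\tilde g(\xi_\ell)=c_\ell+o(1),\qquad\Gamma_\ell=\cN(\lambda\xi_\ell,(1-\lambda^2)I).
\]
By Mehler's formula, with $\beta$ ranging over multi-indices,
\[
\sum_\ell W_\ell\frac{\Gamma_\ell(u)}{\phi_2(u)}=\sum_\beta\lambda^{|\beta|}\,\mathrm h_\beta(u)\sum_\ell c_\ell\,\tilde g(\xi_\ell)\,\mathrm h_\beta(\xi_\ell).
\]
For $|\beta|\le4J+4$ the inner sum is exactly the corresponding Hermite coefficient of $\tilde g$. These terms therefore sum to $g(u)$. Since $|\mathrm h_n(x)|\le(2+2|x|)^n$, the other terms sum to $O((\lambda\Lambda)^{4J+5})=o(\rho^{-J})$. So
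\[
\sum_\ell W_\ell\Gamma_\ell=(1+o(\rho^{-J}))\,\Gamma\quad\text{on }|u|\le4\Lambda.
\]
Both $\Gamma$ and each $\Gamma_\ell$ have mass $1-e^{-\Omega(\Lambda^2)}$ on this region. For $\Gamma$, this follows from the change of variables to $(r-\rho,u_2)$. Hence $\sum_\ell W_\ell=1+o(\rho^{-J})$, and normalizing the weights completes the proof. \qed

\end{document}
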